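# Eulerian digraphs decompose into linearly many cycles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the edges of every Eulerian digraph on $n$ vertices can be partitioned into $O(n)$ directed cycles. This was conjectured by Bienia and Meyniel (1986), Dean (1986), and Bollobás and Scott (1996). The best previous bound was $O(n\log\Delta)$. It follows that every Eulerian digraph of average degree $d$ has a directed cycle of length $\Omega(d)$, which settles another conjecture of Bollobás and Scott. The theorem also implies the recently proved Erdős–Gallai cycle decomposition conjecture, and gives a short new proof of it.

## 1. Introduction

Digraphs are finite and have no loops or parallel edges, but may contain both $xy$ and $yx$. Paths and cycles in digraphs are directed and do not repeat vertices. Cycles of length two are allowed. A digraph $H$ is *Eulerian* if every vertex $v$ has equal in-degree and out-degree, denoted $d_H(v)$. We do not require connectivity.

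### Previous results

Erdős and Gallai conjectured in the 1960s that every $n$-vertex graph decomposes into $O(n)$ cycles and edges. Conlon, Fox and Sudakov [5] proved this for random graphs, for which Korándi, Krivelevich and Sudakov [11] then found the asymptotically optimal number. For general graphs, the easy bound $O(n\log n)$ was improved to $O(n\log\log n)$ in [5], and to $O(n\log^* n)$ by Bucić and Montgomery [4]. Proofs of the conjecture were given in 2026 by OpenAI [13] and by Kim [8].

Bienia and Meyniel [1], Dean [6], and Bollobás and Scott [2] made the stronger conjecture that every Eulerian *digraph* decomposes into $O(n)$ cycles. The best known bound is $O(n\log\Delta)$, where $\Delta$ is the maximum degree. It is due to Knierim, Larcher, Martinsson and Noever [10].

Bollobás and Scott also conjectured the weaker statement that an Eulerian digraph with $m$ edges contains one cycle of length $\Omega(m/n)$. The best known bounds are $\Omega(\max\{m^2/n^3,\sqrt{m/n}\})$, due to Huang, Ma, Shapira, Sudakov and Yuster [7], and $\Omega(m/(n\log\Delta))$ from [10]. The corresponding statement for *paths* follows from the recent Erdős–Sós theorem for Eulerian digraphs, proved by GPT-6 Astra and announced by Mubayi and Verstraete [12]. Riordan and Scott [14] simplified that proof and noted that the cycle problem remained open.

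### New results

We prove both conjectures.

**Theorem 1.** *There is an absolute constant $K$ such that the edges of every Eulerian digraph on $n$ vertices can be partitioned into at most $Kn$ cycles.*

This is best possible up to the value of $K$, since a vertex may have degree $n-1$. The long cycle conjecture is an immediate consequence. It already follows from the first half of our proof, which gives a directed analogue of the heavy cycle theorem of Bondy and Fan [3]. We write $w(H)$ for the total weight of the edges of $H$.

**Theorem 2.** *Let $G$ be an Eulerian digraph on $n$ vertices, and let $w:E(G)\to\mathbb R$ satisfy $w(G)>0$. Then some cycle $C$ has $w(C)\ge w(G)/(24000n)$.*

Write $z^+=\max\{z,0\}$ and $z^-=\max\{-z,0\}$. The *excess* of a digraph is $\operatorname{ex}(G)=\sum_v(d^+(v)-d^-(v))^+$. It is a lower bound on the size of any path decomposition.

**Corollary 3.**

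1. *Every $n$-vertex graph decomposes into at most $Kn$ cycles and at most $n-1$ edges.*
2. *Every $n$-vertex digraph $G$ decomposes into at most $\operatorname{ex}(G)+2Kn$ paths.*
3. *Every $n$-vertex Eulerian multidigraph with edge multiplicities at most $b$ decomposes into at most $Kbn$ cycles.*

Part 1 is the theorem of [8, 13]. For part 2, the previous bound for Eulerian digraphs of average degree $d$ was $n(\log d+1)$, due to Knierim, Larcher and Martinsson [9].

### Method

In Section 2 we attach to each vertex a bounded increasing function of a random vertex labelling. We show that the fractional cycle decomposition number is at most a constant times the total influence of vertices on the functions of their neighbours. This total is $O(n)$. The same inequality controls how much the functions vary along edges.

We then delete random cycles at rates given by an optimal fractional decomposition of the current digraph. Each edge disappears at rate one, while a pair of edges with a common tail is destroyed at rate two. Thus codegrees decay faster than degrees. In Sections 3–5 we deduce that the influence of neighbours, integrated over the whole process, is still $O(n)$.

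The idea of controlling neighbours through their influence on an increasing function comes from the proof of the Erdős–Sós theorem for Eulerian digraphs, in particular the lemma on increasing families in [12, 14]. We use none of the cited theorems. The proof needs only linear programming duality and standard probability.

## 2. Fractional decompositions and influences

A *fractional decomposition* of an Eulerian digraph $H$ assigns numbers $\lambda_C\ge0$ to its cycles so that $\sum_{C\ni e}\lambda_C=1$ for every edge $e$. Let $\tau^*(H)$ be the minimum of $\sum_C\lambda_C$. By linear programming duality,
$$\tau^*(H)=\max\{w(H):\ w:E(H)\to\mathbb R,\ \ w(C)\le1\text{ for all cycles }C\}.\tag{1}$$

**Proposition 4.** *Let $H$ be an Eulerian digraph on $V$. There are nonnegative numbers $I_u(v)$ and $\delta(u,v)=\delta(v,u)$, for $u,v\in V$, with the following properties.*

**(I1)** *For every $v$, we have $I_v(v)=0$ and $\sum_u I_u(v)\le3$.*

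**(I2)** *For all $u,x,y$, we have $|I_u(x)-I_u(y)|\le\delta(x,y)$.*

**(I3)** *For all $x,y\in V$, $S\subseteq V$, $m\ge\max\{|S|,1\}$ and $\varepsilon>0$,*
$$\sum_{u\in S}I_u(x)\le\sum_{u\in S}I_u(y)+\varepsilon m\,\delta(x,y)+10m\,e^{-2\varepsilon^2m}.$$

**(I4)** *We have $\tau^*(H)+\Gamma\le4000\,(J_{\rm out}+J_{\rm in})$, where*
$$\Gamma=\sum_{xy\in E(H)}\delta(x,y),\qquad J_{\rm out}=\sum_{xu\in E(H)}I_u(x),\qquad J_{\rm in}=\sum_{ux\in E(H)}I_u(x).$$

*Proof.* **Step 1: the functions.** Let $w$ attain the maximum in (1). Every weak component of $H$ is strongly connected. Choose one *root* in each component. For a non-root $v$, let $\mathcal Q_v$ be the set of paths from $v$ to the root of its component.

Given a function $\varphi:V\to\mathbb R$ that vanishes on the roots, put
$$c(xy)=w(xy)+\varphi(y)-\varphi(x).$$
Then $c(C)\le1$ for every cycle $C$. Since $H$ is Eulerian, $c(H)=\tau^*(H)$.

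For $\pi\in[0,6]^V$ and a non-root $v$, define
$$h_v(\pi)=\max_{Q\in\mathcal Q_v}\ \min_{x\in V(Q)\setminus\{v\}}\big(c(Q[v,x])+\pi(x)\big),$$
where $Q[v,x]$ is the initial segment of $Q$ ending at $x$. For a root $v$, put $h_v\equiv7/2$. Let
$$\theta(z)=\min\{6,\max\{1,z\}\},\qquad F_v(\pi)=\theta(h_v(\pi)).$$
The functions $h_v$ and $F_v$ are nondecreasing in $\pi$ and do not depend on $\pi(v)$.

Choose $s$ uniformly from $[1/4,3/4]$. Given $s$, form $A\subseteq V$ by including each vertex independently with probability $s$. Let $(s',B)$ be an independent copy of $(s,A)$. Expectations in this proof refer to the random labelling
$$\pi=3\cdot\mathbf 1_A+3\cdot\mathbf 1_B.$$

**Step 2: we can choose $\varphi$ so that**
$$\mathbb E F_v=7/2\quad\text{for every }v.\tag{2}$$

Let $\Phi$ be the set of functions $\varphi$, vanishing on the roots, for which $\mathbb E F_v\ge7/2$ for all $v$. Each $\mathbb E F_v$ is continuous in $\varphi$, so $\Phi$ is closed.

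The set $\Phi$ is nonempty. Indeed, let $\varphi(v)$ be $-L$ times the distance from $v$ to its root. For large $L$, every edge of a shortest path to a root has $c\ge6$, so $F_v\equiv6$ for all non-roots.

The set $\Phi$ is also bounded above in each coordinate. If $\varphi\in\Phi$ and $v$ is not a root, then $h_v(\pi)\ge7/2$ for some $\pi$. Taking $x$ to be the root in the definition of $h_v$ gives $w(Q)-\varphi(v)+6\ge7/2$ for some $Q\in\mathcal Q_v$.

Hence some $\varphi\in\Phi$ maximizes $\sum_v\varphi(v)$. Since $c(Q[u,x])=w(Q[u,x])+\varphi(x)-\varphi(u)$, increasing $\varphi(v)$ cannot decrease $F_u$ for $u\ne v$. If $\mathbb E F_v>7/2$, then $v$ is not a root, and we could increase $\varphi(v)$ slightly and stay in $\Phi$. This proves (2). Fix this $\varphi$.

**Step 3: for every $v$,**
$$\mathbb P(2\le F_v\le5)\ge1/5.\tag{3}$$

This is clear for roots. For a non-root $v$, put
$$q=\mathbb P\big(h_v(3\cdot\mathbf 1_A)\ge2\big),\qquad\alpha=\mathbb P(F_v<2),\qquad\beta=\mathbb P(F_v\ge5).$$
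For both $S=A$ and $S=B$ we have
$$h_v(3\cdot\mathbf 1_S)\le h_v(\pi)\le h_v(3\cdot\mathbf 1_S)+3.$$
As $A$ and $B$ are independent, $\alpha\le(1-q)^2$ and $\beta\le q^2$. Thus $\sqrt\alpha+\sqrt\beta\le1$. By (2) and Markov's inequality applied to $6-F_v$ and $F_v-1$, both $\alpha$ and $\beta$ are at most $5/8$. Therefore
$$\alpha+\beta\le\sqrt{5/8}\,\big(\sqrt\alpha+\sqrt\beta\big)<4/5.$$

**Step 4: every edge $vu$ has $c(vu)\le6$.**

Suppose that $c(vu)>6$. If $u$ is a root, the one-edge path gives $F_v\equiv6$, contrary to (2).

Otherwise choose $\pi$ with $h_u(\pi)\ge7/2$, and a path $Q\in\mathcal Q_u$ attaining $h_u(\pi)$. Every initial segment of $Q$ has $c$-weight at least $-5/2$. If $v$ were on $Q$, then $Q[u,v]$ and the edge $vu$ would form a cycle of weight greater than $1$. So $v$ is not on $Q$. In particular $v$ is not a root, and prepending $vu$ to $Q$ gives a path in $\mathcal Q_v$. This path shows that $h_v\ge c(vu)-5/2>7/2$ for every labelling, again contrary to (2).

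**Step 5: comparing the ends of an edge.** Fix an edge $e=vu$ and write $c=c(e)$. Let $\pi'$ be any labelling with $\pi'(u)=6$ and $\pi'(v)=0$. We claim that
$$F_v(\pi')\ge\theta(z),\qquad\text{where }z=c+\min\{6,h_u(\pi')\}.\tag{4}$$

This is trivial if $z\le1$, so assume $z>1$. If $u$ is a root, the one-edge path gives $h_v(\pi')\ge c+6\ge z$. Otherwise let $Q$ attain $h_u(\pi')$. If $v$ were on $Q$, then
$$z\le c+c(Q[u,v])+\pi'(v)\le1,$$
because $Q[u,v]$ and $e$ form a cycle. So $v$ is not on $Q$, and prepending $e$ gives a path in $\mathcal Q_v$. The minimum in the definition of $h_v(\pi')$ equals $z$ on this path. This proves (4).

For $f\in[1,6]$, let $\gamma(f)=\min\{f-1,\,6-f,\,1\}$. For all real $h$,
$$\theta\big(c+\min\{6,h\}\big)\ge\theta(h)+\min\{c^+,1\}\,\gamma(\theta(h))-c^-.\tag{5}$$
For $c<0$, this holds because $\theta$ is $1$-Lipschitz. For $c\ge0$ and $h\notin(1,6)$, it follows from monotonicity, as $\gamma(\theta(h))=0$. For $c\ge0$ and $1<h<6$, it follows from $\theta(c+h)-h=\min\{c,6-h\}$.

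Let $\pi^{x\to a}$ denote $\pi$ with its value at $x$ changed to $a$. Put
$$\Delta_xF_y=F_y(\pi^{x\to6})-F_y(\pi^{x\to0})\ge0,\qquad R_e=\Delta_uF_v+2\Delta_vF_u.$$
Obtain $\pi'$ from the random labelling $\pi$ by setting $\pi'(u)=6$ and $\pi'(v)=0$. Since $F_y$ does not depend on the label of $y$,
$$F_v(\pi')\le F_v(\pi)+\Delta_uF_v,\qquad|F_u(\pi')-F_u(\pi)|\le\Delta_vF_u.$$
The function $\gamma$ is $1$-Lipschitz, so (4) and (5) give, at the labelling $\pi$,
$$F_u-F_v+\min\{c^+,1\}\,\gamma(F_u)\le R_e+c^-.\tag{6}$$

If $c\ge0$, take expectations in (6). By (2) and (3), we get $\min\{c,1\}\le5\,\mathbb E R_e$. Together with Step 4, this shows that every edge satisfies
$$c(e)^+\le30\,\mathbb E R_e.$$

Define $\delta(x,y)=\mathbb E|F_x-F_y|$. By (2) and (6),
$$\delta(v,u)=2\,\mathbb E(F_u-F_v)^+\le2\,\mathbb E R_e+2c(e)^-.$$
Since $\sum_ec(e)=\tau^*(H)\ge0$, both $\tau^*(H)$ and $\sum_ec(e)^-$ are at most $\sum_ec(e)^+$. Summing over the edges gives
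$$\tau^*(H)+\Gamma\le(30+2+60)\sum_e\mathbb E R_e.\tag{7}$$

**Step 6: influences.** Define
$$\xi_u=\mathbf 1_A(u)-s,\qquad I_u(v)=\mathbb E[\xi_uF_v].$$
Condition on $s$, $s'$ and the labels of all vertices other than $u$, and write $f_a=F_v(\pi^{u\to a})$. The conditional expectation of $\xi_uF_v$ is
$$s(1-s)\big(s'(f_6-f_3)+(1-s')(f_3-f_0)\big)\ge\tfrac3{64}(f_6-f_0).$$
Hence $I_v(v)=0$ and $I_u(v)\ge\frac3{64}\mathbb E\Delta_uF_v\ge0$. It follows that $\mathbb E R_{vu}\le\frac{128}3\big(I_u(v)+I_v(u)\big)$. Now (7) gives (I4), since $92\cdot128/3<4000$.

The function $f(s)=\mathbb E[F_v\mid s]$ is a nondecreasing polynomial on $[1/4,3/4]$ with values in $[1,6]$. Differentiating the probabilities $s^{|A|}(1-s)^{|V|-|A|}$ gives the Margulis–Russo identity
$$\sum_u\mathbb E[\xi_uF_v\mid s]=s(1-s)f'(s).$$
Therefore
$$\sum_uI_u(v)=2\int_{1/4}^{3/4}s(1-s)f'(s)\,ds\le\frac52,$$
which proves (I1). Property (I2) holds because $|\xi_u|\le1$.

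For (I3), let $g=\sum_{u\in S}\xi_u$. Then $|g|\le m$. Hoeffding's inequality, applied conditionally on $s$, gives $\mathbb P(|g|>\varepsilon m)\le2e^{-2\varepsilon^2m}$. Since $|F_x-F_y|\le5$,
$$\mathbb E\big[g\,(F_x-F_y)\big]\le\varepsilon m\,\delta(x,y)+10m\,e^{-2\varepsilon^2m}.\qquad\blacksquare$$

*Proof of Theorem 2.* By (I1), both $J_{\rm out}$ and $J_{\rm in}$ are at most $3n$. Thus $\tau^*(G)\le24000n$. An optimal fractional decomposition satisfies $\sum_C\lambda_Cw(C)=w(G)$, so some cycle has $w(C)\ge w(G)/\tau^*(G)$. ∎

The random labelling plays no further role. From now on we use only the numbers $I_u(v)$ and $\delta(u,v)$ and properties (I1)–(I4).

## 3. The deletion process

Fix an Eulerian digraph $G$ on $n\ge2$ vertices. For every spanning Eulerian subdigraph $H$ of $G$, fix an optimal fractional decomposition $\lambda^H$ and numbers as in Proposition 4.

Let $(G_t)_{t\ge0}$ be the continuous-time Markov chain with $G_0=G$ that jumps from $H$ to $H-E(C)$ at rate $\lambda^H_C$. Each remaining edge is deleted at rate exactly one. Almost surely the chain reaches the edgeless digraph, and the deleted cycles then form a decomposition of $G$. A visit to a state $H$ with at least one edge has mean duration $1/\tau^*(H)$. Hence
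$$\mathbb E[\text{number of deleted cycles}]=\int_0^\infty\mathbb E\,\tau^*(G_t)\,dt.\tag{8}$$

All probabilities now refer to this chain. Throughout, we write
$$p=e^{-t},\qquad d_t(v)=d_{G_t}(v).$$

**Lemma 5.**

(a) *The edges of $G$ leaving a fixed vertex lie in $G_t$ independently, each with probability $p$. The same holds for the edges entering a fixed vertex.*

(b) *For $1\le j\le d_G(v)$, the expected length of time during which $d_t(v)=j$ is $1/j$.*

(c) *Let $u\ne y$, and let $W$ be a set of common in-neighbours of $u$ and $y$ in $G$. Let $Z_t$ count the vertices $x\in W$ with $xu,xy\in E(G_t)$. Then*
$$\mathbb E\,2^{Z_t}\le\exp\big(\tfrac32p^2|W|\big).$$

*Proof.* Let $S$ be a set of edges with a common tail, or with a common head. A cycle contains at most one edge of $S$. So from any state containing $S$, the rate at which some edge of $S$ is deleted is exactly $|S|$. Thus $\mathbb P(S\subseteq E(G_t))=p^{|S|}$, which proves (a). In the same way, $d_t(v)$ decreases in steps of one at rate $d_t(v)$, which proves (b).

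For (c), let $j_C$ be the decrease in $Z$ caused by deleting the cycle $C$ from the current state. A cycle enters each of $u$ and $y$ at most once, so $j_C\in\{0,1,2\}$. No cycle contains both $xu$ and $xy$, so $\sum_C\lambda_Cj_C=2Z$.

Fix $t$. For $0\le r\le t$, put
$$\alpha(r)=3e^{-2(t-r)},\qquad\beta(r)=\frac{\alpha(r)}{1+\alpha(r)},\qquad Y_r=(1+\alpha(r))^{Z_r/2}.$$
Since $\alpha'=2\alpha$, and $(1-\beta)^{j/2}\le1-\beta j/2$ for $0\le j\le2$,
$$\frac d{dr}\mathbb E Y_r=\mathbb E\Big[Y_r\Big(\beta Z_r+\sum_C\lambda^{G_r}_C\big((1-\beta)^{j_C/2}-1\big)\Big)\Big]\le0.$$
Hence $\mathbb E\,2^{Z_t}=\mathbb E Y_t\le Y_0=(1+3p^2)^{|W|/2}\le\exp(\frac32p^2|W|)$. ∎

Below, $I_u(v)$, $\delta$, $\Gamma$, $J_{\rm out}$ and $J_{\rm in}$ denote the quantities attached to $G_t$. The last three are bounded and vanish when $G_t$ has no edges, so their expectations are integrable in $t$.

**Proposition 6.** *For every $0<\varepsilon<1$,*
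$$\int_0^\infty\mathbb E J_{\rm out}\,dt\le3\varepsilon\int_0^\infty\mathbb E\,\Gamma\,dt+O_\varepsilon(n),$$
*and the same holds for $J_{\rm in}$.*

*Proof of Theorem 1, assuming Proposition 6.* Take $\varepsilon=1/24000$. By (I4),
$$\int_0^\infty\mathbb E\,\tau^*(G_t)\,dt+\int_0^\infty\mathbb E\,\Gamma\,dt\le\int_0^\infty\mathbb E\,\Gamma\,dt+O(n).$$
By (8), the process produces a decomposition whose expected number of cycles is $O(n)$. ∎

## 4. Three lemmas

The letter $D$ always denotes a member of $\{1,2,4,\dots\}$. Put
$$V_D=\{x:\ D\le d_G(x)<2D\}.$$
The first lemma concerns only the initial digraph.

**Lemma 7.** *The edges of $G$ can be partitioned into core edges and light edges so that the following hold for every $D$. Here $U_D$ is the set of vertices whose number of outgoing core edges lies in $[D,2D)$.*

(a) *Every vertex receives either no core edges from $U_D$, or at least $D$ of them.*

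(b) *Every vertex receives fewer than $2D$ light edges from $V_D$.*

*Proof.* Start with all edges unmarked, and go through the values $D\le n$ in decreasing order. During stage $D$, call a vertex *active* if its current number of unmarked outgoing edges lies in $[D,2D)$. While some vertex $y$ receives between $1$ and $D-1$ unmarked edges from active vertices, mark all these edges. At the end, call the marked edges light and the others core.

During a stage, only active vertices lose unmarked outgoing edges, so the active set can only shrink. Hence each $y$ is chosen at most once per stage. After stage $D$, a vertex with at least $D$ unmarked outgoing edges never loses another one. So $U_D$ is exactly the active set at the end of stage $D$, and (a) follows.

An edge with its tail in $V_D$ can be marked only in a stage $D'\le D$. In that stage, fewer than $D'$ edges entering any given vertex are marked. Summing over $D'$ gives (b). ∎

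The next lemma replaces influences at a vertex by averages of influences at its out-neighbours. The resulting coefficients are controlled by codegrees.

Fix $D$ and $t$ with $k:=pD\ge1$. Fix a vertex set $X$ and, for each $x\in X$, sets
$$S_x\subseteq N_x\subseteq N_G^+(x)\qquad\text{with }D\le|N_x|<2D.$$
These choices are not random. Define
$$T_x=\{y\in N_x:\ xy\in E(G_t)\},\qquad\mu_y=p\,|\{x\in X:\ y\in N_x\}|.$$
Then
$$\sum_y\mu_y\le2k|X|.\tag{9}$$
Call $x\in X$ *typical* if $|T_x|\ge k/2$. Put
$$a(u,y)=\sum_{\substack{x\in X\text{ typical}\\u\in S_x\cap T_x,\ y\in T_x}}\frac1{|T_x|},\qquad a^*(y)=\max_{u\ne y}a(u,y).$$
By (I1),
$$\sum_ua(u,y)I_u(y)\le3a^*(y).\tag{10}$$
Finally, let $\Gamma_X$ be the sum of $\delta(x,y)$ over the edges $xy$ of $G_t$ with $x\in X$.

**Lemma 8.** *In this setting,*
$$\mathbb E\sum_{x\in X}\sum_{u\in S_x\cap T_x}I_u(x)\le\mathbb E\sum_{u,y}a(u,y)I_u(y)+\varepsilon\,\mathbb E\,\Gamma_X+O_\varepsilon(|X|/k),\tag{11}$$
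*and every vertex $y$ satisfies*
$$\mathbb E\,a^*(y)\le\frac{6p\mu_y}k+O\big(k^{-9/10}\mu_y^{1/10}\big).\tag{12}$$

*Proof.* For a typical $x$, apply (I3) with $S=S_x\cap T_x$ and $m=|T_x|$, and average over $y\in T_x$. This gives
$$\sum_{u\in S}I_u(x)\le\frac1{|T_x|}\sum_{y\in T_x}\sum_{u\in S}I_u(y)+\varepsilon\sum_{y\in T_x}\delta(x,y)+10m\,e^{-2\varepsilon^2m}.$$
The last term is $O_\varepsilon(1/m)=O_\varepsilon(1/k)$.

By Lemma 5(a), $|T_x|$ is binomial with mean at least $k$. By Chebyshev's inequality, $x$ fails to be typical with probability at most $4/k$. In that case its contribution is at most $3$, by (I1). Summing over $x$ proves (11).

For (12), fix $y$. For $u\ne y$, let
$$z_u=|\{x\in X:\ u,y\in N_x\}|,\qquad Z_u=|\{x\in X:\ u,y\in T_x\}|.$$
Then
$$a(u,y)\le2Z_u/k,\qquad p^2z_u\le p\mu_y,\qquad\sum_{u\ne y}p^2z_u\le2k\mu_y.$$
Using Jensen's inequality, Lemma 5(c), and the inequality $e^z-1\le ze^z$, we obtain
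$$2^{\mathbb E\max_uZ_u}\le1+\sum_{u\ne y}\big(\mathbb E\,2^{Z_u}-1\big)\le(1+3k\mu_y)\,e^{3p\mu_y/2}.$$
Thus $\mathbb E\max_uZ_u\le3p\mu_y+\log_2(1+3k\mu_y)$. Since $\log_2(1+3z)=O(z^{1/10})$ uniformly for $z\ge0$, this proves (12). ∎

The last lemma limits how many vertices can have substantial influence at some vertex of large degree.

**Lemma 9.** *Let $k\ge1$, and put $M_u=\max\{I_u(y):\ d_t(y)\ge k^5\}$, with $M_u=0$ if there is no such $y$. Then*
$$\sum_u(M_u-k^{-2})^+\le3\sum_{z:\,d_t(z)\ge1}\frac1{\max\{k^5,d_t(z)\}}+\frac{6\Gamma}{k^3}.$$

*Proof.* We first show that, for every nonnegative function $f$ on the vertices and every $y$ with $d_t(y)\ge k^5$,
$$f(y)\le\sum_{z:\,d_t(z)\ge1}\frac{f(z)}{\max\{k^5,d_t(z)\}}+\frac1{k^5}\sum_{xz\in E(G_t)}|f(x)-f(z)|.\tag{13}$$
By integrating over the level sets of $f$, it suffices to treat $f=\mathbf 1_W$ with $y\in W$. Choose $x\in W$ with $d:=d_t(x)$ as large as possible, so that $d\ge k^5$. Each of the $d$ out-neighbours $z$ of $x$ contributes at least $1/d$ to the right side: through the first sum if $z\in W$, and through the edge $xz$ otherwise. This proves (13).

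Apply (13) to $f_u(z)=(I_u(z)-k^{-2})^+$ at a vertex attaining $M_u$, and sum over $u$. By (I1), $\sum_uf_u(z)\le3$, and for each $z$ at most $3k^2$ of the numbers $f_u(z)$ are nonzero. Hence (I2) gives
$$\sum_u|f_u(x)-f_u(z)|\le6k^2\delta(x,z).$$
The lemma follows. ∎

## 5. Proof of Proposition 6

We use only (I1)–(I3) and the fact that the deletion rates are fractional decompositions. Reversing all edges preserves these properties and $\Gamma$, and exchanges $J_{\rm out}$ with $J_{\rm in}$. So it suffices to treat $J_{\rm out}$.

Implicit constants may now depend on $\varepsilon$. Put $k_0=36/\varepsilon$, and fix the partition from Lemma 7. The *scale* of a core edge is the $D$ for which its tail lies in $U_D$. The scale of a light edge is the $D$ for which its tail lies in $V_D$.

When treating scale $D$, we write $k=pD$. For fixed $D$, we have $dt=-dk/k$. For fixed $t$, the values of $k$ form a geometric progression with ratio two.

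We split the sum $J_{\rm out}=\sum_{xu\in E(G_t)}I_u(x)$ into parts. The *cost* of a part is its expectation, integrated over $t$.

### 5.1. Edges with $k<k_0$

Fix $x\in U_D$. Its outgoing core edges contribute at most $3$ in total, by (I1). The probability that any of them remains at time $t$ is at most $2pD=2k$. So their cost, over the times when $k<k_0$, is at most
$$\int_0^{k_0}6k\,\frac{dk}k=6k_0.$$
The same bound holds for the light edges leaving a vertex of $V_D$. The total cost is at most $12k_0n$.

### 5.2. Core edges with $k\ge k_0$

Apply Lemma 8 with $X=U_D$, and with $S_x=N_x$ equal to the set of heads of the core edges leaving $x$. By Lemma 7(a), each $\mu_y$ is either zero or at least $k$. Hence
$$k^{-9/10}\mu_y^{1/10}\le k^{-9/5}\mu_y.$$
By (9)–(12), the expected contribution of the core edges of scale $D$ is at most
$$\varepsilon\,\mathbb E\,\Gamma_{U_D}+O\big(|U_D|\,(p+k^{-4/5})\big).$$
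The integral of $p+k^{-4/5}$ over the times when $k\ge k_0$ is $O(1)$. The sets $U_D$ are disjoint, so the total cost is at most
$$\varepsilon\int_0^\infty\mathbb E\,\Gamma\,dt+O(n).$$

### 5.3. Light edges with $k\ge k_0$

Apply Lemma 8 with $X=V_D$ and $N_x=N_G^+(x)$, and with $S_x$ equal to the set of heads of the light edges leaving $x$. Write $a_D$ and $a_D^*$ for the resulting coefficients. As above, the last two terms of (11) have total cost at most
$$\varepsilon\int_0^\infty\mathbb E\,\Gamma\,dt+O(n).$$
It remains to bound the cost of
$$\sum_{D:\,k\ge k_0}\ \sum_y\sum_ua_D(u,y)I_u(y).$$

Put $q_y=p\,d_G(y)$. Then $\mu_y\le q_y$, and $d_t(y)$ is binomial with mean $q_y$. Vertices isolated in $G$ contribute nothing, and for every other $y$ we have $dt=-dq_y/q_y$. We divide the pairs $(D,y)$ into three types.

**Type 1: $q_y\le2k^5$.** Use (10) and (12). By (9), the first term of (12), summed over $y$ and $D$, contributes $O(pn)$. Its cost is $O(n)$.

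For the second term, fix $y$ and $t$. The relevant values of $k$ satisfy $k\ge\max\{1,(q_y/2)^{1/5}\}$. Summing the geometric series over these values gives
$$\sum_Dk^{-9/10}q_y^{1/10}=O\big(\min\{q_y^{1/10},\,q_y^{-2/25}\}\big).$$
This has a bounded integral against $dq_y/q_y$ on $(0,\infty)$. So the total cost of Type 1 is $O(n)$.

**Type 2: $q_y>2k^5$ and $d_t(y)<k^5$.** In this case $d_t(y)<q_y/2$. By Chernoff's inequality, this event has probability at most $e^{-q_y/8}$.

The number $a_D^*(y)$ is at most the number of in-neighbours of $y$ in $G_t$ that lie in $V_D$. Thus $\sum_Da_D^*(y)\le d_t(y)$. By (10), the expected contribution of $y$, summed over all scales, is at most $3q_ye^{-q_y/8}$. This also has a bounded integral against $dq_y/q_y$. So the total cost of Type 2 is $O(n)$.

**Type 3: $q_y>2k^5$ and $d_t(y)\ge k^5$.** Fix $D$, and let $\ell_u$ be the number of light edges from $V_D$ to $u$ that remain in $G_t$. The definition of $a_D$ gives $\sum_ya_D(u,y)\le\ell_u$. With $M_u\le3$ as in Lemma 9, the contribution of scale $D$ is therefore at most
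$$\sum_u\ell_uM_u\le k^{-2}\sum_u\ell_u+3\sum_u(\ell_u-3k^2)^++3k^2\sum_u(M_u-k^{-2})^+.\tag{14}$$

By Lemmas 5(a) and 7(b), $\ell_u$ is binomial with mean $\nu_u\le2k\le2k^2$. Also $\sum_u\nu_u\le2k|V_D|$. We have
$$(\ell_u-3k^2)^+\le(\ell_u-\nu_u-k^2)^+\le(\ell_u-\nu_u)^2/k^2,$$
and the variance of $\ell_u$ is at most $\nu_u$. So the first two terms on the right of (14) have total expectation at most
$$4k^{-2}\sum_u\nu_u\le8|V_D|/k.$$
Their cost, summed over $D$, is $O(n)$.

By Lemma 9, the last term of (14) is at most
$$9\sum_{z:\,d_t(z)\ge1}\frac{k^2}{\max\{k^5,d_t(z)\}}+\frac{18\,\Gamma}k.$$
Sum this over the scales with $k\ge k_0$. The terms involving $\Gamma$ add up to at most $36\Gamma/k_0=\varepsilon\Gamma$. For $d\ge1$, splitting the sum at $k=d^{1/5}$ gives
$$\sum_D\frac{k^2}{\max\{k^5,d\}}=O(d^{-3/5}).$$
Finally, by Lemma 5(b),
$$\int_0^\infty\mathbb E\sum_{z:\,d_t(z)\ge1}d_t(z)^{-3/5}\,dt\le n\sum_{j\ge1}j^{-8/5}=O(n).$$
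So the total cost of Type 3 is at most $\varepsilon\int_0^\infty\mathbb E\,\Gamma\,dt+O(n)$.

Adding all the costs gives
$$\int_0^\infty\mathbb E J_{\rm out}\,dt\le3\varepsilon\int_0^\infty\mathbb E\,\Gamma\,dt+O_\varepsilon(n).$$
This proves Proposition 6 and completes the proof of Theorem 1. ∎

## 6. Proof of Corollary 3

1. Remove cycles from the graph until a forest remains. The forest has at most $n-1$ edges. Orient each removed cycle cyclically. Their union is an Eulerian digraph with no cycles of length two, and Theorem 1 decomposes it into at most $Kn$ cycles.

2. Remove cycles until an acyclic digraph remains. This does not change the excess. A maximal nontrivial path in an acyclic digraph runs from a source to a sink, so deleting it lowers the excess by one. Hence the acyclic part decomposes into $\operatorname{ex}(G)$ paths. Apply Theorem 1 to the union of the removed cycles, and split each resulting cycle into two paths.

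3. The multiplicities form an integer circulation $f$ with $0\le f\le b$. By the integrality theorem for circulations, there is an integer circulation $g$ with $\lfloor f/b\rfloor\le g\le\lceil f/b\rceil$. Then $g$ is the indicator of an Eulerian digraph, and $0\le f-g\le b-1$. By induction, the multidigraph splits into $b$ Eulerian digraphs. Apply Theorem 1 to each. ∎

We have not tried to optimize $K$. An example of Dean [6] shows that $K\ge4/3$. Our argument does not determine the best constant, in either the directed or the undirected problem.
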